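# A PROOF THAT THE CONDUCTIVITY EXPONENT OF 3D PERCOLATION EXCEEDS 5/3

Claude

*Autonomous unpublished manuscript*

We prove that the conductivity of bond percolation on the simple cubic lattice vanishes at the threshold faster than $(p-p_c)^{5/3}$. More precisely, we establish the links-and-nodes inequality $t\ge 1+\nu$, with $\nu$ defined through the number of red bonds, and its counterpart for the critical bars used in simulations. No scaling hypothesis is made.

## 1. Introduction

In bond percolation [1] each bond of the cubic lattice is a unit resistor with probability $p$ and an insulator otherwise. The network conducts over large distances only above a threshold $p_c$, and its conductivity is expected to vanish as
$$\sigma(p)\sim(p-p_c)^t. \tag{1}$$
At $p_c$ the conductivity of a sample of width $n$ should decay as $n^{-t/\nu}$, where $\nu$ is the correlation length exponent. Our aim is to prove an explicit bound on $t$.

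Normand and Herrmann [2] obtained $t/\nu=2.26\pm0.04$ from the conductances of long bars. Work on cubes gave $2.282\pm0.005$ [3]. The most precise estimate we know is $2.283\pm0.003$ [4], which corresponds to $t\approx2.00$. These values are extrapolations and depend on the assumed corrections to scaling.

Much less has been proved. The links-and-nodes picture [5], together with Coniglio's count of the red (singly connected) bonds [6], predicts $t\ge1+\nu$, but it presupposes scaling. Chayes and Chayes [7] bounded the conductivity by static quantities whose exponents are not known rigorously in three dimensions. Golden's inequalities $1\le t\le2$ [8] concern a hierarchical model of the backbone, and the results of Gu, Hutchcroft and Li [9] concern high dimensions. We know of no earlier proof, on the cubic lattice, of the links-and-nodes inequality or of any explicit bound $t\ge t_0>1$.

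Using recent static estimates of Feng [10] and of Guo, Li and Zeng [11], we show that for some constants $c,C>0$
$$\sigma(p)\le C\,(p-p_c)^{5/3+c}\qquad\text{for all }p>p_c. \tag{2}$$
Section 2 develops the tools, Section 3 states and proves the results, and Section 4 discusses their scope.

## 2. Method

**Samples.** We place two electrode planes at distance $n$ and take periods $n_1,n_2\ge n/2$ in the other two directions. If $G$ is the conductance between the electrodes, the conductivity of the sample is $n\,\mathbb E[G]/(n_1n_2)$. Let $\sigma_n(p)$ be its supremum over the periods, and let $\sigma(p)=\limsup_n\sigma_n(p)$. This covers both cubes and the bars of [2]. Free side faces can only lower $G$.

**Notation.** Distances are in the maximum norm. The box of radius $r$ about $z$ is $B(z,r)$, we write $B(r)=B(0,r)$, and $\partial B(r)$ is its outer layer. Radii are rounded down, and boxes about a bond are centred at its lower end.

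A bond is *inside* a set if both its ends are in the set. The *annulus* $(r,R)$ consists of the bonds inside $B(R)$ but not inside $B(r)$. A *crossing* of it is a path in it from $B(r)$ to $\partial B(R)$.

Bonds carry independent uniform labels in $[0,1]$, and a bond is $p$-open if its label is at most $p$. "Open" means $p_c$-open unless another law is specified. A bond is *pivotal*, or red, for a connection if its state decides whether the connection exists. Constants $c,C>0$ may change from line to line.

Put $\pi(r)=\mathbb P(0\leftrightarrow\partial B(r))$ and $W(r,R)=\mathbb P(B(r)\leftrightarrow\partial B(R))$. Let $e$ be the bond from $o=0$ to $o'=(1,0,0)$. Let $\alpha(r)$ be the probability that, using the bonds inside $B(r)$ other than $e$, both $o$ and $o'$ are joined to $\partial B(r)$ but not to each other. Then
$$\Phi(r)=r^3\alpha(r)$$
measures the number of red bonds in a box of radius $r$. Finally, $\alpha(r,R)$ is the probability that the annulus $(r,R)$ has two open crossings that are not joined in it.

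**Known results.** Besides the Harris and BK inequalities and Russo's formula [1], we use three results.

(A) [11, Theorem 1.1] There are $0<\kappa\le a<1$ and $K_0$ such that, for $1\le r\le R$,
$$c\,(r/R)^a\le \pi(R)/\pi(r)\asymp W(r,R)\le C\,(r/R)^\kappa .$$
Moreover $\mathbb P(0\leftrightarrow x\text{ in }B(K_0r))\ge c\,\pi(r)^2$ for $r\le|x|\le2r$.

(B) [10, Theorem 2] On any finite graph with independent bonds of arbitrary probabilities, for disjoint vertex sets $X,A$ and any set $T$,
$$\mathbb P(X\leftrightarrow T)\ge\tfrac13\,\mathbb P(X\leftrightarrow A)\,\min_\gamma\mathbb P(\gamma\leftrightarrow T).$$
Here $\gamma$ runs over the self-avoiding paths from $X$ to $A$, regarded as fixed vertex sets. Feng's form is $\mathbb P(X\not\leftrightarrow T\mid X\leftrightarrow A)\le\max_\gamma\mathbb P(\gamma\not\leftrightarrow T)^{1/3}$ for a single vertex $X$. Ours follows by contracting $X$.

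(C) [12, Section 3] Let $F,H$ be $\{0,1\}$-valued functions of finitely many independent variables. Suppose a randomized algorithm determines $H$ and reads variable $z$ with probability $\delta_z$. Then
$$\operatorname{Cov}(F,H)\le\sum_z\delta_z\,\mathbb P(\text{resampling }z\text{ changes }F).$$

Call $B(z,r)$ *sealed* if no open path joins it to $\partial B(z,2r)$. This has probability at least $c$, uniformly in $r$. Indeed, choose $K$ with $W(s,Ks)\le\frac12$ for all $s$, cover the box by a bounded number of boxes of radius $r/2K$, and apply the Harris inequality. Bounded $r$ is immediate.

**Gluing.** A *chain* is a sequence of boxes $B_i=B(z_i,r_i)$, $0\le i\le k$, in which consecutive boxes intersect and their radii differ by a factor at most 2. With $K_1=10K_0+5$, its *tube* is $T=\bigcup_iB(z_i,K_1r_i)$ and its *doubled tube* is $T^+=\bigcup_iB(z_i,2K_1r_i)$. The first lemma combines (A) and (B) in the manner of [11].

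**Lemma 1.** *Consider independent percolation on a finite part of the lattice containing $T$, with probability $p_c$ inside $T$ and arbitrary probabilities elsewhere. If $X$ and $X'$ avoid $T$, then*
$$\mathbb P(X\leftrightarrow X')\ge c^{\,k+1}\,\mathbb P(X\leftrightarrow B_0)\,\mathbb P(X'\leftrightarrow B_k).$$

*Proof.* We first show that any two connected subsets of $B(5r)$ of diameter at least $r$ are joined in $B(K_1r)$ with probability at least $c$. We may assume that $r$ is large.

Choose points $x,x'$ in the two sets with $|x-x'|\ge r/2$, and put $j=\lfloor r/10\rfloor$. For $0\le i\le j$, choose points $w_i,w_i'$ of the sets with $|w_i-x|=|w_i'-x'|=i$. Let $Z$ count the pairs $(w_i,w'_{i'})$ that are joined in $B(K_1r)$. By (A), $\mathbb EZ\ge c\,r^2\pi(r)^2$.

Let $d=|w_i-w_{i'}|\ge|i-i'|$. If $w_i$ and $w_{i'}$ both reach $\partial B(x,2j)$, each has an arm to distance $d/3$. If $2d\le j$, the annulus $(2d,j)$ about $w_i$ is also crossed. These events are independent, so by (A) the probability is at most $C\pi(d)\pi(r)$. The same holds independently about $x'$. Since $a<1$, we have $\sum_{d\le j}\pi(d)\le Cr\pi(r)$. Hence $\mathbb EZ^2\le Cr^4\pi(r)^4$, and $\mathbb P(Z>0)\ge c$.

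Every path from $X$ to $B_i$ contains a piece of diameter at least $r_i$ in $B(z_i,2r_i)$. Also $B_{i+1}\subset B(z_i,5r_i)$. Thus (B) gives $\mathbb P(X\leftrightarrow B_{i+1})\ge c\,\mathbb P(X\leftrightarrow B_i)$. Likewise $\mathbb P(X'\leftrightarrow\gamma)\ge c\,\mathbb P(X'\leftrightarrow B_k)$ for every path $\gamma$ from $X$ to $B_k$. A last application of (B), with $A=B_k$ and target $X'$, finishes the proof. ∎

The next lemma is the main tool. It shows that two distinct clusters approaching a box can be joined through a red bond, whatever their surroundings. Separating arms before gluing them goes back to Kesten's planar work [13].

Consider independent percolation on a finite part of the lattice containing $B(R)$, with probability $p_c$ inside $B(R)$ and arbitrary probabilities elsewhere. Let $X,Y$ lie outside $B(R)$. For $s\le R$, let $f(s)$ be the probability that, after the bonds inside $B(s)$ are deleted, $X$ and $Y$ are both joined to $B(s)$ but not to each other. This is nondecreasing in $s$.

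**Lemma 2.** *For every $D$ there is $C_D$ such that, whenever $1\le r\le R/16$,*
$$\alpha(r)f(16r)\le C_D\big[\mathbb P(e\text{ is pivotal for }X\leftrightarrow Y)+\alpha(r)(r/R)^D\big]. \tag{3}$$

*Proof.* Delete $e$. By monotonicity we may take $D$ large, and $r\ge r_0$ for a constant $r_0$ fixed below.

*Step 1: choice of scales.* Among the radii $u=4^j\cdot16r\le R$, $j\ge0$, choose one maximizing $u^{-D}f(u)$. If $4u>R$, then $f(16r)\le(64r/R)^D$ and we are done. Otherwise $f(4u)\le4^Df(u)$.

Among the radii $v=4^{-j}r\ge r_0$, $j\ge0$, choose one maximizing $v^D\alpha(v)$. Then $\alpha(v/4)\le4^D\alpha(v)$ or $v<4r_0$. In either case
$$f(u)\alpha(v)\ge(u/16v)^Df(16r)\alpha(r).$$
It therefore suffices to prove, with $C_0$ independent of $D$, that
$$\mathbb P(e\text{ is pivotal})\ge c_D\,(v/u)^{C_0}f(u)\alpha(v). \tag{4}$$

*Step 2: separation.* Let $M$ be a large multiple of $K_1$. Put $s=u/J$ and $s'=v/J$, where $J$ will be large depending on $D$, and set $r_0=10J$.

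Let $\mathcal X,\mathcal Y$ be the clusters of $X,Y$ after the bonds inside $B(2u)$ are deleted. Let $x,y$ be their lexicographically first points on $\partial B(2u)$, which we call *tips*. The clusters are *separated* if they are disjoint, both tips exist, and each tip is farther than $Ms$ from the other cluster.

Condition on $\mathcal X$ and on the bonds not inside $B(4u)$. This fixes $x$. For a disjoint cluster $\mathcal Y$ to come within $Ms$ of $x$, unrevealed bonds must cross the annulus $(Ms,u)$ about $x$. The same argument applies to $y$. So the event defining $f(u)$ occurs with separated clusters with probability at least
$$f(u)-2W(Ms,u)f(4u)\ge f(u)/2,$$
by (A), once $J$ is large.

Similarly, let $\mathcal X',\mathcal Y'$ be the clusters of $o,o'$ inside $B(v/2)$, with tips $x',y'$ on $\partial B(v/2)$. Define separation using $Ms'$. Conditioning on one cluster and on the bonds inside $B(v/4)$ shows that the event defining $\alpha(v)$ occurs with separated clusters with probability at least
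$$\alpha(v)-2W(Ms',v/5)\,\alpha(v/4)\ge\alpha(v)/2.$$
If instead $v<4r_0$, we get probability at least $c_D$ by opening two opposite straight segments and closing all other bonds inside $B(v)$.

At the cost of a factor depending only on $J$, we also require $x,y$ to lie within $s$ of fixed points $x_0,y_0\in\partial B(2u)$, and $x',y'$ to lie within $s'$ of fixed points $x_0',y_0'\in\partial B(v/2)$. Call such a quadruple of separated clusters *good*.

*Step 3: two tubes.* We choose a chain from $B(x_0,s)$ to $B(x_0',s')$ and a chain from $B(y_0,s)$ to $B(y_0',s')$, with tubes $T_x,T_y$, as follows.

The two axes run radially from radius $2u$ to radius $u$. They then turn, staying apart, to reach opposite halves of the first coordinate axis at radius $u/2$. They follow this axis down to radius $2v$, and approach $x_0',y_0'$ in the reverse manner. The boxes have radii $s$ and $s'$ in the two end portions. Along the coordinate axis their radii are increased to a small fixed fraction of the distance to the origin.

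Since $|x_0-y_0|\ge(M-2)s$ and $|x_0'-y_0'|\ge(M-2)s'$, for large $M$ this gives the following properties.

- There are at most $k=C(J)+C\log(u/v)$ boxes, and the coefficient of the logarithm does not depend on $J$.
- $T_x^+$ and $T_y^+$ are disjoint, lie in $B(3u)$, and avoid $o,o'$.
- For good clusters, $T_x^+$ avoids $\mathcal Y\cup\mathcal Y'$ and $T_y^+$ avoids $\mathcal X\cup\mathcal X'$.

*Step 4: insulation.* Condition on four good clusters, and call the bonds not revealed by them *fresh*. Consider these decreasing events of the fresh bonds:

1. $\mathcal X$ is not joined to $\mathcal Y$ by fresh bonds that are not inside $B(u)$.
2. $\mathcal X'$ is not joined to $\mathcal Y'$ by fresh bonds inside $B(v)$.
3. The boxes $B(u)$, $B(v/2)$ and all boxes $B(z_i,K_1r_i)$ of the two tubes are sealed in the fresh bonds.

Events 1 and 2 are implied by the events defining $f(u)$ and $\alpha(v)$, which involve disjoint sets of bonds. By Step 2 and the Harris inequality, the clusters are good and 1–3 hold with probability at least $c_D\,c^kf(u)\alpha(v)$.

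In that case no open path joins $\mathcal X\cup\mathcal X'\cup T_x$ to $\mathcal Y\cup\mathcal Y'\cup T_y$. Indeed, a shortest such path uses only fresh bonds. By 3 it can neither start in $T_x$ nor end in $T_y$. If it starts in $\mathcal X$, it starts on $\partial B(2u)$, so by 3 it avoids $B(u)$, contradicting 1. If it starts in $\mathcal X'$, then by 3 it stays in $B(v)$, contradicting 2.

Let $\mathcal D$ be the event that no open path joins $X\cup\{o\}\cup T_x$ to $Y\cup\{o'\}\cup T_y$. It does not depend on the bonds inside the tubes. Let $\mathcal E$ be the intersection of four events:

- $X\leftrightarrow B(x_0,s)$ and $Y\leftrightarrow B(y_0,s)$, by bonds not inside $B(2u)$;
- $o\leftrightarrow B(x_0',s')$ and $o'\leftrightarrow B(y_0',s')$, inside $B(v/2)$.

We have shown that $\mathbb P(\mathcal D\cap\mathcal E)\ge c_D\,c^kf(u)\alpha(v)$.

*Step 5: gluing.* Now condition only on the bonds not inside the tubes, and suppose that $\mathcal D$ holds. The four events in $\mathcal E$ depend on disjoint sets of tube bonds, so they are independent. The events $X\leftrightarrow o$ and $Y\leftrightarrow o'$ are also independent. Applying Lemma 1 in each tube and averaging gives
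$$\mathbb P(\mathcal D,\ X\leftrightarrow o,\ Y\leftrightarrow o')\ge c^k\,\mathbb P(\mathcal D\cap\mathcal E).$$
On this event $e$ is pivotal, which proves (4). ∎

**Counting red bonds.** For $z\in m\mathbb Z^3$, the *tile* $z$ consists of the bonds whose lower end lies in $z+[0,m)^3$. Let $\ell\ge10m$, work in $B(8\ell)$, and set $X=B(\ell)$, $Y=\partial B(8\ell)$. A tile is *central* if it meets the annulus $(2\ell,4\ell)$. Let $E_z$ be the event that $X$ and $Y$ are both joined to $B(z,m)$ but not to each other.

**Lemma 3.** *For any random subconfiguration of the critical configuration whose tiles are independent,*
$$\mathbb P(X\leftrightarrow Y)\le C(m/\ell)^\kappa\sum_{z\text{ central}}\mathbb P(E_z). \tag{5}$$

*Proof.* Apply (C) to the tiles. Let $F$ indicate $X\leftrightarrow Y$, and let $H$ indicate a crossing of the annulus $(2\ell,4\ell)$. Since $F\le H$, sealing gives $\operatorname{Cov}(F,H)\ge c\,\mathbb EF$.

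To determine $H$, choose $j$ uniformly in $[2\ell,4\ell]$ and explore the clusters of $\partial B(j)$ in that annulus. Only central tiles are read, each with probability at most $C(m/\ell)^\kappa$ by (A). Resampling tile $z$ changes $F$ with probability at most $2\,\mathbb P(E_z)$. ∎

**Lemma 4.** *There is $K_*$ such that, for $1\le r<R$,*
$$\alpha(r,R)\ge c\,(r/R)^{3-\kappa}, \tag{6}$$
$$\alpha(r)\,\alpha(16r,2R)\le C\alpha(R)\quad\text{if }R\ge K_*r, \tag{7}$$
$$c\,(R/r)^\kappa\le\Phi(R)/\Phi(r)\le(R/r)^3, \tag{8}$$
$$\Phi(r)\le C\big(r^3\pi(r)\big)^{1/2}\le Cr^{(3-\kappa)/2}. \tag{9}$$

*Proof.* For (6) we may assume $R\ge5r$. Apply (5) at $p_c$ with $m=r$ and $\ell=2R$. Its left side is at least $c$ by (A). There are at most $C(R/r)^3$ central tiles, and $\mathbb P(E_z)\le\alpha(r,R)$ for each.

For (7), freeze the annulus $(R,2R)$ and let $N$ be the number of its crossing clusters. Sealing and BK give $\mathbb EN^2\le C$. Apply Lemma 2 with $D=4$ to each pair of these clusters, taking their traces on $\partial B(2R)$ as $X$ and $Y$. Pivotality has probability at most $\alpha(R)$. Summing over pairs and averaging gives
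$$\alpha(r)\alpha(16r,2R)\le C\big[\alpha(R)+\alpha(r)(r/R)^4\big].$$
By (6), the last term can be absorbed when $R/r$ is large. Now (8) follows from (6), (7) and the monotonicity of $\alpha$.

For (9), take $m=r$ and $\ell=Kr$ with $K$ a large constant. Let $S$ be the set of bonds in central tiles. By (5), $\sum_z\mathbb P(E_z)\ge c$. For a bond $g$ in tile $z$, the quantity $f(16r)$ about $g$ is at least $\mathbb P(E_z)$. Lemma 2, with $R=\ell/2$ and $D=4$, therefore gives
$$\sum_{g\in S}\mathbb P(g\text{ pivotal})\ge\Phi(r)\,(c-C/K)\ge c'\Phi(r).$$

We bound this sum from above by the argument of O'Donnell and Servedio [14]. Explore the cluster of $X$ bond by bond, and let $\omega_g\in\{0,1\}$ be the state of $g$. The exploration determines the indicator $F$ of $X\leftrightarrow Y$, so
$$p_c(1-p_c)\sum_{g\in S}\mathbb P(g\text{ pivotal})=\mathbb E\Big[F\sum_{g\in S}(\omega_g-p_c)\mathbf 1_{g\text{ examined}}\Big].$$
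The terms of the inner sum are orthogonal, and each $g\in S$ is examined with probability at most $2\pi(\ell/2)$. Cauchy–Schwarz gives (9). ∎

## 3. Results and Analysis

For $p>p_c$, let $\xi(p)$ be the least $r$ with $(p-p_c)\Phi(r)\ge1$. It is finite by (8).

**Theorem.** *For every $\delta>0$ there is $C$ such that, for all $p>p_c$ and $n\ge1$,*
$$\sigma(p)\le C\,\frac{(p-p_c)^{1-\delta}}{\xi(p)},\qquad \sigma_n(p_c)\le\frac{C\,n^{\delta}}{n\,\Phi(n)}. \tag{10}$$
*In particular, for every $\delta>0$,*
$$\sigma(p)\le C\,(p-p_c)^{1+2/(3-\kappa)-\delta}. \tag{11}$$
*Since $\kappa>0$, this proves (2).*

Fix a small $\eta>0$, on which constants may now depend. For a large integer $m$, set
$$\lambda=m^\eta,\qquad\varepsilon=\frac1{\lambda\Phi(m)},\qquad\ell=\lambda^{7/\kappa}m,\qquad q=p_c-\varepsilon,\qquad p=p_c+\varepsilon .$$
We show that lowering the density to $q$ destroys connections at scale $\ell$, and that few bonds with labels between $q$ and $p$ can restore them. These two facts yield a trial potential of small energy.

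**Lemma 5.** *The annulus $(\ell,8\ell)$ has a $q$-open crossing with probability at most $Cm^{-6}$.*

*Proof.* We combine (C) with a local weakening of the network, in the spirit of [15]. Give each tile of side $m$ an independent switch, which is on with probability $w\in[0,\lambda^{-3}]$. Keep the $q$-open bonds in tiles that are switched on, and the $p_c$-open bonds elsewhere.

Let $\Theta(w)$ be the probability of $X\leftrightarrow Y$, with $X,Y$ as in Lemma 3. Russo's formula gives $-\Theta'(w)=\sum_zI_z$, where $I_z$ is the probability that switch $z$ is pivotal.

Fix a central tile $z$ and put $R=\lambda m$. Let $\mathcal Z$ be the set of tiles meeting $B(z,2R)$. Then $|\mathcal Z|\le C\lambda^3$, so $(1-w)^{|\mathcal Z|}\ge c$. Let $\omega^0$ be the configuration with all switches in $\mathcal Z$ turned off, and let $\mathbb P^0$ be its law. Given the other switches, Lemma 2 applies to $\omega^0$ about each bond of tile $z$.

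Write $P_g=\mathbb P^0(g\text{ pivotal})$ for a bond $g$ of this tile. Lemma 2 gives
$$P_g\ge\alpha(m)\big[c\,\mathbb P^0(E_z)-\lambda^{-D}\big]. \tag{12}$$

Suppose two bonds $g,g'$ of the tile, at distance $d\ge8$, are both open and pivotal. Put $r=\lfloor d/4\rfloor$. Then the event defining $\alpha(r)$ occurs about each bond, and the event defining $f(16r)$ occurs about $g$. These three events are independent, so Lemma 2 bounds the probability by $C\alpha(r)(P_g+\lambda^{-D})$. For $d<8$ we use the bound $P_g$. By (8), the sum over $g'$ is at most $C\Phi(m)(P_g+\lambda^{-D})$.

Call a bond *weak* if its label lies in $(q,p_c]$. By inclusion–exclusion, tile $z$ contains a weak pivotal bond with probability at least
$$\varepsilon\sum_gP_g-C\varepsilon^2\Phi(m)\sum_g(P_g+\lambda^{-D})\ \ge\ \frac c\lambda\,\mathbb P^0(E_z)-Cm^3\lambda^{-D}.$$
Here we used (12) and $\varepsilon\Phi(m)=1/\lambda$. Such a bond makes switch $z$ pivotal in $\omega^0$. Hence
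$$\mathbb P^0(E_z)\le C\lambda I_z+Cm^3\lambda^{1-D}.$$

If $E_z$ occurs in the actual configuration, then either it occurs in $\omega^0$, or $X\leftrightarrow Y$ holds in $\omega^0$ but not in the actual configuration. Restoring the switches of $\mathcal Z$ one at a time bounds the probability of the second alternative by $(1-w)^{-|\mathcal Z|}\sum_{z'\in\mathcal Z}I_{z'}$. Summing over $z$ gives
$$\sum_{z\text{ central}}\mathbb P(E_z)\le-C\lambda^3\Theta'(w)+C\ell^3\lambda^{1-D}.$$

Choose $D$ so that $\ell^3\lambda^{1-D}\le m^{-6}$. Since $(m/\ell)^\kappa=\lambda^{-7}$, Lemma 3 gives
$$\Theta\le-C\lambda^{-4}\Theta'+Cm^{-6}.$$
Integration yields $\Theta(\lambda^{-3})\le e^{-c\lambda}+Cm^{-6}$. The switched configuration contains all $q$-open bonds, so the lemma follows. ∎

Let $\alpha^*(r,R)$ be the probability that the annulus $(r,R)$ has two $p$-open crossings that are not joined by any $q$-open path in it. This quantity is submultiplicative over disjoint annuli. Call a bond an *$s$-bridge* if its label lies in $(q,p]$ and the event defining $\alpha^*(1,s)$ occurs about it. This has probability $2\varepsilon\,\alpha^*(1,s)$.

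**Lemma 6.** *We have $\alpha^*(1,8m)\le C\lambda^{1/2}\alpha(m)$.*

*Proof.* We start with a deterministic observation. Let $s\ge2$, and let $Q$ be a $q$-open cluster of a subgraph $\Gamma$, of diameter at least $4s$. Let $\gamma$ be a $p$-open walk that starts in $Q$ and contains no $s$-bridge. Suppose $\Gamma$ contains all bonds within distance $s+1$ of $\gamma$. Then

(∗) $\gamma$ has no stretch of diameter at least $4s$ that avoids $Q$.

Otherwise, the last bond by which $\gamma$ leaves $Q$ before that stretch would be an $s$-bridge, with one crossing in $Q$ and the other along $\gamma$.

*Step 1: long $p$-open paths meet large $q$-open clusters.* Put
$$\vartheta(r)=\max\Big(\varepsilon,\ \max_{2\le s\le r}\varepsilon s^3\alpha^*(1,s)\Big).$$
Call the annulus $(r,2r)$ *defective* if it has a $p$-open crossing none of whose vertices has a $q$-open arm to distance $r/10$. Let $\psi(r)$ be the probability of this event, which depends only on the bonds inside $B(3r)$. For bounded $r$ we have $\psi(r)\le C\varepsilon$, because a defect requires a label in $(q,p]$.

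Let $r\ge80$ and $s=r/40$. Suppose $\gamma$ makes the annulus $(100r,200r)$ defective and contains no $s$-bridge. If a vertex of $\gamma$ had a $q$-open arm to distance $r/10$, then by (∗) its $q$-open cluster would come within $5s$ of both ends of $\gamma$. That vertex would then have an arm to distance $10r$, a contradiction.

So no vertex of $\gamma$ has such an arm. Near the two ends of $\gamma$ there are therefore defective annuli $(r,2r)$ centred on $r\mathbb Z^3$, and they depend on disjoint sets of bonds. Hence
$$\psi(100r)\le C\psi(r)^2+C\vartheta(r).$$
By induction, $\psi(r)\le C\vartheta(r)$ whenever $\vartheta(r)$ is below a fixed small constant.

*Step 2: comparison in one annulus.* For such $r\ge80$ and for $R\ge8r$, we claim that
$$\alpha^*(8r,8R)\le\alpha(16r,4R)+C(R/r)^3\vartheta(r). \tag{13}$$
Outside an event whose probability is bounded by the last term, $B(8R)$ contains no $s$-bridge and no centre in $r\mathbb Z^3$ of a defective annulus $(r,2r)$.

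Let $\Gamma$ be the annulus $(8r,8R)$, and take two crossings as in the definition of $\alpha^*$. Restrict them to crossings of $(10r,6R)$. Each meets a $q$-open cluster of $\Gamma$ of diameter at least $4s$, and these clusters $Q_1,Q_2$ are distinct. By (∗), each $Q_i$ contains a crossing of $(16r,4R)$.

These two crossings are not joined by a $p$-open path in that annulus. Otherwise a walk from $Q_1$ along that path and then along the crossing in $Q_2$ would violate (∗). They are therefore two $p_c$-open crossings that are not joined at $p_c$, which proves (13).

*Step 3: induction on the scale.* Let $r_k=K^k$ with $K$ a large constant. By (7) there is $C_1\ge1$, independent of $K$, with
$$2\alpha(16r_k,4r_{k+1})\le C_1\,\alpha(r_{k+1})/\alpha(r_k).$$
Choose $K$ so that $C_1\le K^{\eta/2}$. We prove by induction that, for $k\ge1$ with $r_k\le m$,
$$\alpha^*(1,8r_k)\le C_1^k\,\alpha(r_k)/\alpha(r_1). \tag{14}$$

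The case $k=1$ is trivial. Suppose (14) holds up to $k$. Since $C_1^k\le\lambda^{1/2}$, (8) gives
$$\vartheta(r_k)\le C_K\lambda^{1/2}\varepsilon\,\Phi(m)=C_K\lambda^{-1/2}.$$
For large $m$, (6) and (13) then give $\alpha^*(8r_k,8r_{k+1})\le2\alpha(16r_k,4r_{k+1})$. Submultiplicativity proves (14) for $k+1$.

Taking the largest $k$ with $r_k\le m$ and using (8) finishes the proof. ∎

*Proof of the theorem.* First let the electrodes be the planes $x_1=0$ and $x_1=h$, with $40\ell\le h\le80\ell$ and with periods at least $20\ell$. Define three sets of vertices:

- $Q$: those joined by a $q$-open path to the lower half $\{x_1\le h/2\}$;
- $V_+$: those joined to the upper electrode by a $p$-open path avoiding $Q$;
- $V_-$: those joined to the lower electrode by a $p$-open path avoiding $V_+$.

Both $Q$ and $V_+$ are unions of $q$-open clusters. Put $\chi=0$ on $V_-$ and $\chi=1$ elsewhere, and then reset $\chi=1$ on the upper electrode. The lower electrode lies in $V_-$, and the reset affects only vertices of $Q$.

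Suppose $\chi$ changes across a $p$-open bond $g$. Call $g$ *exceptional* if it has an end in $Q$ with $x_1\ge3h/4$. By Lemma 5, this has probability at most $Cm^{-6}$.

If $g$ is not exceptional, it joins a vertex of $V_-\cap Q$ to a vertex of $V_+$. It is then not $q$-open, and it lies at distance at least $h/4-1$ from both electrodes. One end is joined to the lower electrode outside $V_+$, and the other to the upper electrode within $V_+$. No $q$-open path joins these two paths. So $g$ is an $8m$-bridge.

Let $\omega_p$ be the set of $p$-open bonds. We use the trial potential $\bar\chi=\mathbb E[\chi\mid\omega_p]$, which has the correct values on the electrodes. Given $\omega_p$, a $p$-open bond fails to be $q$-open with probability $2\varepsilon/p$. Hence, for $g\in\omega_p$,
$$(\nabla_g\bar\chi)^2\le\frac{4\varepsilon}{p}\,\mathbb P(g\text{ is an }8m\text{-bridge}\mid\omega_p)+2\,\mathbb P(g\text{ is exceptional}\mid\omega_p).$$
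The averaging has gained a factor $\varepsilon$, which accounts for the resistance of the red bonds.

By the Dirichlet principle and Lemma 6, the conductivity of this slab is at most
$$Ch^2\big[\varepsilon^2\alpha^*(1,8m)+m^{-6}\big]\le\frac{C\lambda^{14/\kappa}}{m\,\Phi(m)} .$$

A thicker sample can be cut into slabs of this kind. Extend each slab potential by 0 below and by 1 above, and average these potentials. This gives the same bound up to a constant. Since conductance increases with the density, we obtain
$$\sigma_n(p')\le\frac{C\,m^{14\eta/\kappa}}{m\,\Phi(m)}\qquad\text{if }\ p'-p_c\le\frac1{m^\eta\Phi(m)}\ \text{ and }\ n\ge40\,m^{1+7\eta/\kappa}. \tag{15}$$

At $p'=p_c$, take the largest admissible $m$. By (8), $m\Phi(m)\ge(m/n)^4\,n\Phi(n)$. For small $\eta$ this gives the second bound in (10).

For $p'$ slightly above $p_c$, put $\xi=\xi(p')$ and $m=\xi^{1-2\eta/\kappa}$. By (8), we have $(p'-p_c)\Phi(\xi)\asymp1$ and $\Phi(m)\le C\xi^{-2\eta}\Phi(\xi)$. So (15) applies for all large $n$, and it gives
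$$\sigma(p')\le C\,\xi^{22\eta/\kappa}\,(p'-p_c)/\xi .$$
Also by (8), $\xi\le C(p'-p_c)^{-1/\kappa}$. For small $\eta$ this proves the first bound in (10). Bounded $n$, and densities away from $p_c$, are covered by enlarging $C$.

Finally, (9) gives $\xi(p')\ge c\,(p'-p_c)^{-2/(3-\kappa)}$, a sharpened form of the bound $\nu\ge2/d$ of [16]. This proves (11). ∎

The theorem does not require any exponent to exist. If $\Phi(r)=r^{1/\nu+o(1)}$, as in Coniglio's relation [6], then (10) reads
$$t\ge1+\nu,\qquad t/\nu\ge1+1/\nu,$$
where the second inequality concerns the decay exponent of the critical bars.

For comparison with simulations one may insert the published numerical values $1/\nu=1.1410(15)$ and $\beta/\nu=0.47705(15)$ [17], the latter being the decay exponent of $\pi$. Only the first line of the table is free of such input.

| Additional input | Consequence |
|---|---|
| None | $t>5/3$ |
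| Measured $\beta/\nu$, through (9) | $t\ge1.79$ |
| Measured $1/\nu$, as the exponent of $\Phi$ | $t\ge1.87$ and $t/\nu\ge2.13$ |

## 4. Conclusion

We have proved that $\sigma(p)=O\big((p-p_c)^{5/3+c}\big)$ for bond percolation on the cubic lattice, and that the links-and-nodes bound holds both in the bulk and for critical bars. The numerical value $t\approx2.00$ is thus supported from below by an explicit theorem.

The result is one-sided. It does not narrow the error bars of [2–4], and it does not decide the Alexander–Orbach conjecture discussed in [2]. The proof takes (A) and (B) from recent preprints, and (A) itself uses an annulus estimate from a companion paper of [11]. Site percolation would require the corresponding inputs. An explicit upper bound on $t$ would need control of the resistance of the multiply connected parts of the backbone, which our trial potential ignores.

## References

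1. G. Grimmett, *Percolation*, 2nd ed. (Springer, Berlin, 1999).
2. J.-M. Normand and H.J. Herrmann, arXiv:cond-mat/9602081.
3. G.G. Batrouni, A. Hansen and B. Larson, Phys. Rev. E **53**, 2292 (1996).
4. B. Kozlov and M. Laguës, Physica A **389**, 5339 (2010).
5. A.S. Skal and B.I. Shklovskii, Sov. Phys. Semicond. **8**, 1029 (1975); P.G. de Gennes, J. Physique Lett. **37**, L1 (1976).
6. A. Coniglio, J. Phys. A **15**, 3829 (1982).
7. J.T. Chayes and L. Chayes, Commun. Math. Phys. **105**, 133 (1986).
8. K. Golden, Phys. Rev. Lett. **65**, 2923 (1990); Commun. Math. Phys. **143**, 467 (1992).
9. C. Gu, T. Hutchcroft and X. Li, *Diffusivity and metric exponents for slightly supercritical percolation in high dimensions*, arXiv:2611.30115.
10. Y. Feng, *Polynomial decay of the one-arm probability for critical percolation in dimensions three and higher*, arXiv:2612.24674.
11. H. Guo, X. Li and Y. Zeng, *Quasi-multiplicativity and scaling relations in three-dimensional critical percolation*, arXiv:2612.50439.
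12. R. O'Donnell, M. Saks, O. Schramm and R.A. Servedio, Proc. 46th IEEE FOCS, 31 (2005).
13. H. Kesten, Commun. Math. Phys. **109**, 109 (1987).
14. R. O'Donnell and R.A. Servedio, SIAM J. Comput. **37**, 827 (2007).
15. M. Aizenman and G. Grimmett, J. Stat. Phys. **63**, 817 (1991); H. Duminil-Copin, A. Raoufi and V. Tassion, Ann. Math. **189**, 75 (2019).
16. J.T. Chayes, L. Chayes, D.S. Fisher and T. Spencer, Phys. Rev. Lett. **57**, 2999 (1986).
17. J. Wang, Z. Zhou, W. Zhang, T.M. Garoni and Y. Deng, Phys. Rev. E **87**, 052107 (2013).
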